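\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\CH}{{\rm CH}}
\newcommand{\an}{{\rm an}}
\newcommand{\cont}{{\rm cont}}
\newcommand{\dR}{{\rm dR}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\spe}{{\rm sp}}
\newcommand{\Fil}{{\rm Fil}}
\newcommand{\on}{\ {\rm on}\ }
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator*{\holim}{holim}

\begin{document}
\title[Formal cycle classes via rigid analytic cycles]{Formal cycle classes and the variational Hodge conjecture via rigid analytic cycles}
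\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{algebraic cycle, Chow group, formal scheme, rigid geometry, Stein space, continuous $K$-theory, variational Hodge conjecture}
\subjclass[2020]{Primary 14C25; Secondary 14C30, 14C35, 14G22, 19E15}

\begin{abstract}
Let $X$ be a regular flat projective scheme over a complete discrete valuation ring, with smooth generic fiber. We give a cycle model for the continuous $K_0$ of the thickenings of its special fiber. Modulo classes supported on the special fiber, and after inverting a factorial, this group is the Chow group of rigid analytic cycles on the Jouanolou torsor of the generic fiber.

Thus the algebraization step that is missing in the approach of Bloch, Esnault and Kerz to the variational Hodge conjecture can always be carried out with analytic cycles. For smooth $X$ over a $p$-adic ring or over $\overline{\Q}[[t]]$, we deduce that a rational cycle class on the special fiber satisfies the Hodge condition if and only if it is the specialization of a rigid analytic cycle class.
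\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this article, we show that the cycle classes on the formal completion of a projective scheme over a discrete valuation ring are represented by actual cycles in rigid analytic geometry, and that the relations among them are the analytic rational equivalences. This is Theorem \ref{thm:main}. It gives an analytic form of the variational Hodge conjecture in every codimension, Theorem \ref{thm:hodge}.

\subsection{Background and motivation}

Let $V$ be a complete discrete valuation ring with uniformizer $\pi$, fraction field $F$ and residue field $k$. For a $V$-scheme $X$, consider the fat fibers $X_m:=X\otimes_V V/(\pi^m)$. The usual Chow groups do not distinguish $X_m$ from $X_1$. Algebraic $K$-theory does, and so does the motivic cohomology of Elmanto--Morrow \cite{EM}.

For the fat points $\Spec(k[t]/(t^m))$, Park--\"Unver \cite{PU} and J. Park \cite{Park} proposed to recover the missing information from cycles over $k[[t]]$. The article \cite{Park} works in the Milnor range with formal schemes, and uses rigid analytic cycles on their generic fibers as a tool.

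\medskip

A main reason to want such descriptions is the problem of deforming algebraic cycles. Let $X$ be smooth and projective over $V$. The variational Hodge conjectures of Grothendieck and of Fontaine--Messing predict that the class of a cycle on $X_1$ comes from a cycle on $X$ as soon as it lies in the correct step of the Hodge filtration of $X_F$. Bloch--Esnault--Kerz \cite{BEK1}, \cite{BEK2} split the problem along the maps
$$
K_0(X)\longrightarrow K_0^{\cont}(X):=\pi_0\holim_m K(X_m)\longrightarrow K_0(X_1).
$$
Their work, with that of Morrow \cite{Mor1}, Beilinson \cite{Bei} and Antieau--Mathew--Morrow--Nikolaus \cite{AMMN}, shows that the Hodge condition describes the image of the second map. What remains is to algebraize the resulting formal classes. This is open, and the first map is in general far from surjective \cite[Appendix B]{BEK2}.

So one may first ask whether a formal class is a cycle in any geometric sense. Analytic cycles on $X_F^{\an}$ give nothing new, because they are algebraic by GAGA. We show that the answer becomes positive once $X_F$ is replaced by an affine variety with the same Chow groups.

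\subsection{The central result}\label{sec:central}

Let $X\subset\mathbb{P}^N_V$ be a connected regular closed subscheme, flat over $V$, such that $X_F$ is smooth. Let $J$ be the variety of idempotent $(N+1)\times(N+1)$ matrices of rank one whose image is a point of $X_F$. This is the torsor of Jouanolou \cite{Jou}. It is smooth and affine, and $J\to X_F$ is a torsor under a vector bundle. Hence $J$ and $X_F$ have the same Chow groups and the same cohomology.

Let $J^{\an}$ be the associated rigid analytic space. We write $K_0(J^{\an})$ for the Grothendieck group of its analytic vector bundles, and $\CH^q(J^{\an})$ for its group of analytic cycles of codimension $q$ modulo analytic rational equivalence.

\begin{thm}\label{thm:main}
Let $V$ be any complete discrete valuation ring, let $X$ and $J$ be as above, and let $d=\dim J$.
\begin{enumerate}
\item There is an exact sequence
$$
G_0(X_1)\longrightarrow K_0^{\cont}(X)\overset{\alpha}{\longrightarrow}K_0(J^{\an})\longrightarrow 0,
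$$
whose first map is induced by push-forward to $X$. On classes coming from $K_0(X)$, the map $\alpha$ is pull-back to $J$ followed by analytification.
\item There is a Chern character isomorphism
$$
\ch:K_0(J^{\an})[1/d!]\overset{\sim}{\longrightarrow}\bigoplus_q\CH^q(J^{\an})[1/d!].
$$
\item If $X$ is smooth over $V$, there are specialization maps $\spe:\CH^q(J^{\an})\to\CH^q(X_1)$, and $\spe(\ch(\alpha(x)))=\ch(x|_{X_1})$ for all $x\in K_0^{\cont}(X)_{\Q}$.
\end{enumerate}
\end{thm}

The sequence in (1) is the counterpart of the localization sequence $G_0(X_1)\to K_0(X)\to K_0(J)\to0$. Comparing the two, we see that $K_0(X)\to K_0^{\cont}(X)$ and $K_0(J)\to K_0(J^{\an})$ have the same cokernel. So algebraizing formal classes is the same problem as algebraizing classes of analytic vector bundles on one smooth affine variety.

\subsection{The cycles}

An analytic cycle on a rigid space $Y$ is a \emph{locally finite} sum of irreducible closed analytic subsets. It is rationally trivial if it is a locally finite sum of divisors of meromorphic functions on such subsets (Definition \ref{defn:CH}). On $J^{\an}$ the components may be transcendental, and there may be infinitely many of them.

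Part of Theorem \ref{thm:main} holds on every smooth quasi-Stein space. This class contains the analytifications of all smooth affine varieties.

\begin{thm}\label{thm:stein}
Let $Y$ be a smooth connected quasi-Stein space of dimension $d$ over $F$. Then there are isomorphisms
$$
K_0(Y)\simeq K_0^{\cont}(Y),\qquad \ch:K_0(Y)[1/d!]\simeq\bigoplus_q\CH^q(Y)[1/d!].
$$
\end{thm}

Here $K^{\cont}(Y)$ is the continuous $K$-theory of Morrow and Kerz--Saito--Tamme \cite{KST}, recalled in \S\ref{sec:cont}.

Grothendieck's comparison of $K_0$ with Chow groups does not apply directly. The ring $\cO(Y)$ is in general not noetherian, and the structure sheaf of an analytic subset need not have a finite resolution by vector bundles. We get around this with a tower of regular noetherian localizations of $\cO(Y)$. The analytic cycles form the limit of the cycle groups of this tower, and the analytic vector bundles compute $\pi_0$ of the homotopy limit of its $K$-theory.

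\subsection{Benefits of the Stein model}

It is essential to use all of $J^{\an}$. For smooth $X$, the part of $J^{\an}$ in the unit polydisc has the same $K_0$ as $X_1$. It sees neither the thickenings nor the Hodge condition.

The same loss occurs in the formal model of \cite{Park}. By Example 2.2.6 of that article, the equation $y=1+t$ has no solution on the formal cube. So the graph map there kills the unit $1+t$, and its Theorem 1.2.1(2) cannot hold as stated. We use no result of \cite{Park}.

The lost information is recovered by increasing the radius. The part of $J^{\an}$ of radius $|\pi|^{-r}$ has a model $J_r$, which is a torsor over $X$ that acquires a section over $X_r$. Letting the radius grow therefore amounts to letting the thickness grow. This is carried out in \S\ref{sec:models}.

The idea of using growing radii is due to Kerz--Saito--Tamme, whose work \cite{KST}, \cite{KST2} is the closest to ours and was also motivated by the algebraization problem. They prove $K_0=K_0^{\cont}$ for affinoids, and they prove invariance of continuous $K$-theory under the analytic affine line in the presence of regular models. See \cite{DYZ} and \cite{A1} for recent extensions. Our Proposition \ref{prop:torsor} is a version of this invariance for torsors, with a direct proof, and the models $J_r$ imitate their rescaled simplices. What we add is the passage from these homotopy limits to global vector bundles and cycles, and its consequences.

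\subsection{Connections to the variational Hodge conjecture}\label{sec:intro hodge}

Suppose that $X$ is smooth over $V$ and that we are in one of two cases:
\begin{enumerate}
\item[(\textbf{P})] $F$ has characteristic $0$, and $k$ is perfect of characteristic $p>0$.
\item[(\textbf{E})] $V=k[[t]]$, and $k$ is algebraic over $\Q$.
\end{enumerate}
Each $\xi\in\CH^q(X_1)_{\Q}$ has a class $\cl(\xi)\in H^{2q}_{\dR}(X_F/F)$. In case (\textbf{P}) it is the image of the crystalline class under the Berthelot--Ogus isomorphism. In case (\textbf{E}) it is the horizontal extension of the de Rham class.

\begin{thm}\label{thm:hodge}
In case {\rm(\textbf{P})} or {\rm(\textbf{E})}, the following are equivalent for $\xi\in\CH^q(X_1)_{\Q}$:
\begin{enumerate}
\item $\cl(\xi)\in\Fil^qH^{2q}_{\dR}(X_F/F)$.
\item $\xi=\spe(z)$ for some $z\in\CH^q(J^{\an})_{\Q}$.
\end{enumerate}
When they hold, for every nonempty affine open $U\subset X$ the class $\xi|_{U_1}$ is the specialization of an element of $\CH^q(U_F^{\an})_{\Q}$.
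\end{thm}

No growth condition is imposed on the cycles. Over $\mathbb{C}$, by contrast, every rational class of even degree on a smooth affine variety is analytic, whether or not it is a Hodge class (see Cornalba--Griffiths \cite{CG}).

We call $\cl(\spe(z))$ the \emph{class} of $z\in\CH^q(J^{\an})_{\Q}$, and we call the classes obtained in this way \emph{analytic}. For an algebraic cycle, this is its usual de Rham class. See also Remark \ref{remk:etale}.

\begin{cor}\label{cor:hodge}\leavevmode
\begin{enumerate}
\item In cases {\rm(\textbf{P})} and {\rm(\textbf{E})}, the variational Hodge conjecture for $X$ holds if and only if every analytic class is algebraic.
\item Suppose $F$ is finite over $\Q_p$ and $X$ is smooth with geometrically connected fibers. Then the K\"unneth components of the diagonal of $X_F$ are analytic.
\item For every CM field and every dimension, the generic abelian variety of split Weil type has a model over $\overline{\Q}[[t]]$ on which all Weil classes are analytic.
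\end{enumerate}
\end{cor}

We do not prove that analytic classes are algebraic, so the variational Hodge conjecture itself remains open. We also do not treat higher Chow groups.

\subsection{The relative parts}

The kernel of the specialization map is described by differential forms.

\begin{thm}\label{thm:relative}\leavevmode
\begin{enumerate}
\item Suppose $F$ is finite over $\Q_p$ and $X$ is smooth. There is an exact sequence
$$
\bigoplus_q\frac{H^{2q-1}_{\dR}(X_F)}{\Fil^q}\to\CH^*(J^{\an})_{\Q}\overset{\spe}{\to}\CH^*(X_1)_{\Q}\to\bigoplus_q\frac{H^{2q}_{\dR}(X_F)}{\Fil^q},
$$
whose first map has countable kernel.
\item Suppose $k$ has characteristic $0$ and $X=W\otimes_kk[[t]]$, with $W$ smooth, connected and projective over $k$. Then
$$
\CH^*(J^{\an})_{\Q}\simeq\CH^*(W)_{\Q}\oplus\bigoplus_qH^q(W,\mathbb{W}\Omega_W^{q-1}),
$$
where $\mathbb{W}\Omega_W^{\bullet}$ is the big de Rham--Witt complex.
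\end{enumerate}
\end{thm}

Part (1) is a form of Jacobi inversion: the $p$-adic intermediate Jacobians of all codimensions are realized by analytic cycles. For a smooth quartic surface it gives $\CH^2(J^{\an})_{\Q}=\Q$. So the infinite dimensionality of zero-cycles found by Mumford disappears under analytic rational equivalence.

\bigskip

\textbf{Conventions.}
The letter $K$ denotes non-connective algebraic $K$-theory \cite{TT}, and $M_{\Q}:=M\otimes\Q$. For a tower of spectra $E_j$, we often use the Milnor sequence
$$
0\to{\varprojlim}^1\pi_{i+1}E_j\to\pi_i\holim E_j\to\varprojlim\pi_iE_j\to0.
$$

\section{Some definitions and recollections}

In this section we define the analytic Chow groups, and recall the facts on continuous $K$-theory and on stability that we need.

\subsection{Quasi-Stein spaces and cycles}\label{sec:stein}

A rigid space $Y$ over $F$ is \emph{quasi-Stein} if it has an admissible covering by affinoids $Y_0\subset Y_1\subset\cdots$, with $Y_j=\Sp(A_j)$, such that each map $A_{j+1}\to A_j$ has dense image. From now on, $Y$ is a smooth connected quasi-Stein space of dimension $d$, with a fixed covering of this kind by nonempty affinoids. We put $R:=\cO(Y)=\varprojlim A_j$, with the inverse limit topology.

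\begin{lem}\label{lem:stein}\leavevmode
\begin{enumerate}
\item Each map $R\to A_j$ is flat and has dense image.
\item The functor of global sections is exact on coherent sheaves $\mathcal{F}$, and we have $\mathcal{F}(Y)\otimes_RA_j=\mathcal{F}(Y_j)$.
\item The closed ideals of $R$ are exactly the ideals $\mathcal{I}(Y)$ for coherent ideal sheaves $\mathcal{I}$.
\item An irreducible closed analytic subset $Z\subset Y$ has pure dimension. With its reduced structure, $\cO(Z)$ is a domain. The space $Y$ is irreducible.
\end{enumerate}
\end{lem}

\begin{proof}
For (1)--(3), see Kiehl \cite{Kiehl} and Schneider--Teitelbaum \cite[\S3]{ST}. For (4), see Conrad \cite[\S2]{Conrad}.
\end{proof}

Let $Y^{(q)}$ be the set of irreducible closed analytic subsets of codimension $q$, and put $\kappa(Z):={\rm Frac}(\cO(Z))$. Given abelian groups $M_Z$, let $\prod'M_Z$ be the group of families $(m_Z)$ such that each $Y_j$ meets only finitely many $Z$ with $m_Z\neq0$.

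\begin{defn}\label{defn:CH}
Put $z^q(Y):=\prod'_{Z\in Y^{(q)}}\mathbb{Z}$, and
$$
\CH^q(Y):={\rm coker}\Big({\rm div}:{\prod}'_{W\in Y^{(q-1)}}\kappa(W)^{\times}\to z^q(Y)\Big).
$$
For nonzero $a,b\in\cO(W)$, the cycle ${\rm div}(a/b)$ is the difference of the cycles of the subspaces $\{a=0\}$ and $\{b=0\}$ of $W$. Multiplicities are computed as lengths on affinoids.\qed
\end{defn}

See Y. Cai \cite{Cai} for a general treatment of cycles on analytic spaces.

\subsection{Continuous $K$-theory}\label{sec:cont}

For a noetherian $V$-scheme $Z$, put
\begin{gather*}
K^{\cont}(Z):=\holim_mK(Z_m),\qquad D(Z):=\holim_mK(Z,Z_m),\\
C(Z):={\rm cofib}\big(K(Z\on Z_1)\to K^{\cont}(Z)\big).
\end{gather*}
These spectra are contravariant in $Z$. The last map factors through $K(Z)$, so the localization theorem \cite[7.4]{TT} gives a natural fiber sequence
\begin{equation}\label{eqn:DKC}
D(Z)\to K(Z_F)\to C(Z).
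\end{equation}

\begin{lem}\label{lem:invariance}
A morphism $f:Z'\to Z$ of noetherian $V$-schemes induces an equivalence $C(Z)\simeq C(Z')$ in each of the following cases:
\begin{enumerate}
\item $f$ is proper, and is an isomorphism over $F$.
\item $Z=\Spec(B)$ and $Z'=\Spec(\widehat{B})$, where $\widehat{B}$ is the $\pi$-adic completion.
\end{enumerate}
\end{lem}

\begin{proof}
In case (1), the pro-cdh descent theorem of Kerz--Strunk--Tamme \cite[Theorem A]{KStT} says that $\{K_i(Z,Z_m)\}_m\to\{K_i(Z',Z'_m)\}_m$ is an isomorphism of pro-groups for all $i$. Hence $D(Z)\simeq D(Z')$, and we apply \eqref{eqn:DKC}. In case (2), we have $Z'_m=Z_m$, and the $K$-theories with supports agree by excision \cite[7.1]{TT}.
\end{proof}

Let $A_j^{\circ}\subset A_j$ be the subring of power-bounded elements. As $A_j$ is reduced and $F$ is discretely valued, $A_j^{\circ}$ is finite over any flat $V$-model of $A_j$ of topologically finite type \cite[\S6.4.1]{BGR}. In particular it is noetherian and $\pi$-adically complete. Following \cite{KST}, we put
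$$
K^{\cont}(Y):=\holim_jC(A_j^{\circ}),\qquad K_0^{\cont}(Y):=\pi_0K^{\cont}(Y).
$$

The next lemma is known (cf.\ \cite[\S5]{KST}). The vanishing in degree $-1$ is what makes formal classes geometric, so we include the argument, which goes back to Drinfeld \cite{Drinfeld}.

\begin{lem}\label{lem:low}
Let $B$ be a commutative ring that is complete with respect to an ideal $I$. Then $K_1(B,I)=1+I$ and $K_0(B,I)=K_{-1}(B,I)=0$.
\end{lem}

\begin{proof}
The ideal $I$ lies in the Jacobson radical. So $K_1(B,I)=1+I$, and $K_1(B)\to K_1(B/I)$ is surjective \cite[III.2]{Weibel}. By lifting of idempotents, $K_0(B)\simeq K_0(B/I)$. It remains to show that $K_{-1}(B)\to K_{-1}(B/I)$ is injective.

Let $\Gamma B$ be the ring of infinite matrices with finitely many nonzero entries in each row and column. Let $\Sigma B$ be its quotient by the ideal of finite matrices. Then $K_0(\Gamma B)=0$ and $K_{-1}(B)=K_0(\Sigma B)$ \cite[III.4]{Weibel}. Free modules have class zero in $K_0(\Sigma B)$, so every element is the class of an idempotent matrix $\bar e$.

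Suppose that this class vanishes in $K_0(\Sigma(B/I))$. After adding identity and zero blocks, the image of $\bar e$ is conjugate by an elementary matrix to a diagonal matrix of zeros and ones. It therefore lifts to an idempotent matrix over $\Gamma(B/I)$. Choose a matrix $e$ over $\Gamma B$ lifting both this idempotent and $\bar e$. Then $x:=e-e^2$ has finitely many nonzero entries, all in $I$. So the series
$$
\phi:=\sum_{n\geq1}\binom{2n-1}{n}x^n
$$
converges to a finite matrix that commutes with $e$. We have $(2e-1)^2=1-4x$ and $(1-4x)(\phi+\phi^2)=x$. It follows that $e+(2e-1)\phi$ is idempotent. It lifts $\bar e$, so the class of $\bar e$ comes from $K_0(\Gamma B)=0$.
\end{proof}

\subsection{Stability}

We use the following theorems of Serre, Bass and Vaserstein (see \cite[I.2, III.1]{Weibel}).

\begin{lem}\label{lem:stability}
Let $B$ be a commutative noetherian ring of dimension at most $d$, and let $n\geq d+3$. Every element of $K_0(B)$ of constant rank $n$ is the class of a projective module, which is unique up to isomorphism. Moreover, $GL_n(B)/E_n(B)\simeq K_1(B)$.
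\end{lem}

\section{On the cycles of a quasi-Stein space}\label{sec:cycles}

We keep the notations of \S\ref{sec:stein}. In this section we express both the cycles and the vector bundles of $Y$ through one tower of noetherian rings, and then compare them.

\subsection{Noetherian localizations}

Let $S_j\subset R$ be the set of functions that are invertible in $A_j$, and put $R_j:=S_j^{-1}R$. Since $S_{j+1}\subset S_j$, the ring $R_j$ is a localization of $R_{j+1}$. We write $I(Z)\subset R$ for the ideal of a closed analytic subset $Z$.

\begin{lem}\label{lem:Rj}\leavevmode
\begin{enumerate}
\item The map $R_j\to A_j$ is faithfully flat. The ring $R_j$ is a regular noetherian domain of dimension at most $d$.
\item The map $Z\mapsto I(Z)R_j$ is a bijection from the set of $Z\in Y^{(q)}$ that meet $Y_j$ to the set of primes of height $q$ in $R_j$. The residue field at $I(Z)R_j$ is $\kappa(Z)$.
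\item Under these bijections, the map ${\rm div}$ of Definition \ref{defn:CH} is the inverse limit of the divisor maps of the schemes $\Spec(R_j)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The map is flat by Lemma \ref{lem:stein}. Suppose that $f_1,\dots,f_n\in R$ generate the unit ideal of $A_j$, say $\sum a_if_i=1$. Approximate $a_i$ by $b_i\in R$. Then $\sum b_if_i$ is close to $1$ in $A_j$, so it lies in $S_j$. Thus the $f_i$ generate the unit ideal of $R_j$, which proves faithful flatness. Being noetherian, being regular and the bound on the dimension all descend along faithfully flat maps.

(2) If $Z$ is irreducible and meets $Y_j$, then $I(Z)$ is prime and disjoint from $S_j$. It determines $Z$ by Lemma \ref{lem:stein}(2).

Conversely, let $\mathfrak{p}\subset R_j$ be prime, and put $P=\mathfrak{p}\cap R$. By (1), $P$ is the kernel of $R\to A_j/\mathfrak{p}A_j$. Ideals of $A_j$ are closed, so $P$ is closed. Hence $R/P=\cO(Z)$ for a closed analytic subspace $Z$ that meets $Y_j$. A global section of the nilradical of $\cO_Z$ is nilpotent in $A_j/\mathfrak{p}A_j$. It is therefore nilpotent in the domain $R/P$, so it is zero. Thus $Z$ is reduced. If $Z$ were a union of two smaller analytic subsets, nonzero functions vanishing on them would have product zero. Thus $Z$ is irreducible.

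By faithful flatness, the height of $\mathfrak{p}$ is that of $\mathfrak{p}A_j$, which is the codimension of $Z$.

(3) The ideal $I(Z)A_j$ defines the reduced space $Z\cap Y_j$. So flat pull-back along $R_j\to A_j$ sends $[Z]$ to the sum of the components of $Z\cap Y_j$, each with multiplicity one. Flat pull-back commutes with taking divisors. Hence multiplicities computed in $R_j$ agree with those computed in $A_j$.
\end{proof}

\subsection{Vector bundles}

Let $(B_j)$ be one of the towers $(R_j)$ and $(A_j)$. A \emph{system} over $(B_j)$ is a sequence of finitely generated projective $B_j$-modules $P_j$ with isomorphisms $P_{j+1}\otimes B_j\simeq P_j$.

A vector bundle $E$ on $Y$ gives the system $E(Y)\otimes_RB_j$. For $B_j=R_j$, these modules are finitely generated and projective by faithfully flat descent. The construction is exact in $E$.

\begin{lem}\label{lem:systems}
Every system over $(B_j)$ comes from a vector bundle on $Y$.
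\end{lem}

\begin{proof}
For $(A_j)$, this is gluing. Let $(P_j)$ be a system over $(R_j)$, and let $E$ be the bundle with $E(Y_j)=P_j\otimes A_j$. Put $\kappa=\kappa(Y)$. All $P_j$ lie in one $\kappa$-vector space $M=P_j\otimes\kappa$, and $E(Y_j)\subset M\otimes_RA_j$ by flatness.

Let $e\in E(Y)$, and let $f\in\varprojlim(\kappa\otimes_RA_j)$ be one of its coordinates in a basis of $M$. The ideals $\{a\in A_j\mid af\in A_j\}$ are nonzero, and they are compatible with the flat maps $A_{j+1}\to A_j$. So they form a nonzero coherent ideal sheaf, which has a nonzero global section $a$. Then $af\in R$, and $f\in\kappa$. This shows that $e\in M$.

The image of $e$ in $(M/P_j)\otimes_{R_j}A_j$ is zero, so $e\in P_j$ by faithful flatness. We obtain compatible maps $E(Y)\otimes_RR_j\to P_j$. They become isomorphisms over $A_j$, so they are isomorphisms.
\end{proof}

\begin{prop}\label{prop:bundles}
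Both maps
$$
K_0(Y)\longrightarrow\pi_0\holim_jK(R_j)\longrightarrow\pi_0\holim_jK(A_j)
$$
are isomorphisms.
\end{prop}

\begin{proof}
Write $[E]$ for the image of a bundle $E$ in $\pi_0\holim K(B_j)$.

\medskip

\textbf{Claim 1:} \emph{For either tower, each $x\in\pi_0\holim K(B_j)$ has the form $[E]-[\cO^n]$.}

Let $x_j\in K_0(B_j)$ be the image of $x$. Since $Y$ is connected, all $x_j$ have the same constant rank. After adding a trivial bundle, we may assume that this rank is at least $d+3$. By Lemma \ref{lem:stability}, we have $x_j=[P_j]$, and there are isomorphisms $P_{j+1}\otimes B_j\simeq P_j$. By Lemma \ref{lem:systems}, we get a bundle $P$ such that $x-[P]$ lies in the subgroup $\varprojlim^1K_1(B_j)$.

For $n\geq d+3$, any element of this subgroup is represented by matrices $g_j\in GL_n(B_j)$. Let $Q$ be the bundle of the system of free modules $B_j^n$ glued by the $g_j$. The element is then $[Q]-[\cO^n]$, by naturality of the Milnor sequence for the maps $BGL_n(B_j)\to\Omega^{\infty}K(B_j)$. We take $E=P\oplus Q$.

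\medskip

\textbf{Claim 2:} \emph{If $n\geq d+3$ and $[E]=[\cO^n]$ in $\pi_0\holim K(A_j)$, then $E$ is free.}

By Lemma \ref{lem:stability}, each $E(Y_j)$ has a basis $\mathbf{e}_j$. Write $\mathbf{e}_{j+1}=\mathbf{e}_jg_j$ on $Y_j$, with $g_j\in GL_n(A_j)$. The class of $(g_j)$ in $\varprojlim^1K_1(A_j)$ is zero. So after changing the bases we may assume that each $g_j$ is trivial in $K_1(A_j)$, which means that $g_j\in E_n(A_j)$.

We now use the approximation argument familiar from Cartan's theorems. The image of $E_n(A_{j+1})$ is dense in $E_n(A_j)$. For $j=0,1,\dots$ in turn, replace $\mathbf{e}_{j+1}$ by $\mathbf{e}_{j+1}v$, where $v\in E_n(A_{j+1})$ is close to $g_j^{-1}$ on $Y_j$. This keeps $g_{j+1}$ elementary. So we may assume that $|g_j-1|\leq2^{-j-1}$ in the supremum norm of $Y_j$.

These norms are complete, and they decrease under restriction. Hence the product $h_j=g_jg_{j+1}\cdots$ converges in $GL_n(A_j)$. The bases $\mathbf{e}_jh_j$ are compatible with restriction, so they trivialize $E$.

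\medskip

By Claim 1, the group $K_0(Y)$ surjects onto both homotopy groups. It remains to prove that the composite is injective. Suppose $[E]=[E']$ in $\pi_0\holim K(A_j)$. Applying Claim 1 to $-[E]$, we find $E''$ and $n\geq d+3$ with $[E\oplus E'']=[E'\oplus E'']=[\cO^n]$. By Claim 2, both sums are free of rank $n$. Hence $E$ and $E'$ have the same class in $K_0(Y)$.
\end{proof}

\subsection{The Chern character}

We first recall what we need about Chern classes. Let $\mathcal{K}_q$ be the Zariski sheaf of Quillen $K$-groups. Gillet \cite{Gillet} constructs universal Chern classes in $H^q(BGL,\mathcal{K}_q)$. For $q\geq1$, the $q$-th Newton polynomial in these classes gives a morphism
\begin{equation}\label{eqn:newton}
s_q:\Omega^{\infty}K(-)\longrightarrow\Omega^{\infty}\big(R\Gamma(-,\mathcal{K}_q)[q]\big)
\end{equation}
of presheaves of pointed spaces on noetherian $F$-schemes of finite dimension. It is additive up to homotopy.

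On a regular such scheme, the Gersten complex is a flasque resolution of $\mathcal{K}_q$, by Quillen \cite{Quillen} and Panin \cite{Panin}. Hence $H^q(-,\mathcal{K}_q)=\CH^q$. We normalize the sign of this identification so that $s_q=q!\,\ch_q$ on vector bundles.

Since \eqref{eqn:newton} is pointed, it induces maps with supports. By the Riemann--Roch theorem without denominators (\cite{Gillet}, \cite[\S15.3]{Fulton}), it sends the structure sheaf of the origin of $\mathbb{A}^q_F$ to $q!$ times the origin.

\medskip

By Lemma \ref{lem:Rj}, the Gersten complexes of the rings $R_j$ form a tower with surjective transition maps. Its limit ends with the map ${\rm div}$ of Definition \ref{defn:CH}, in degrees $q-1$ and $q$. Therefore
$$
H^q\big(\holim_jR\Gamma(\Spec(R_j),\mathcal{K}_q)\big)=\CH^q(Y).
$$
With Proposition \ref{prop:bundles}, the morphism \eqref{eqn:newton} gives a homomorphism $s_q:K_0(Y)\to\CH^q(Y)$. Let $s_0$ be the rank, and put $\ch:=\sum_{q=0}^ds_q/q!$. By naturality, this restricts to the usual Chern character on each $\Spec(A_j)$.

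\begin{prop}\label{prop:chern}
The map $\ch:K_0(Y)[1/d!]\to\bigoplus_q\CH^q(Y)[1/d!]$ is an isomorphism.
\end{prop}

\begin{proof}
We carry out Grothendieck's argument in the homotopy limit. Let $\mathbf{K}^q_j$ be the $K$-theory spectrum of the abelian category of finitely generated $R_j$-modules whose support has codimension at least $q$. Put $\mathbf{K}^q:=\holim_j\mathbf{K}^q_j$. Then $\mathbf{K}^{d+1}=0$. Since $R_j$ is regular, Proposition \ref{prop:bundles} gives $\pi_0\mathbf{K}^0=K_0(Y)$. Let $\Phi^q\subset K_0(Y)$ be the image of $\pi_0\mathbf{K}^q$.

By localization and d\'evissage \cite[\S7.5]{Quillen}, the group $\pi_i(\mathbf{K}^q_j/\mathbf{K}^{q+1}_j)$ is the direct sum of the groups $K_i(\kappa(Z))$ over those $Z\in Y^{(q)}$ that meet $Y_j$. The transition maps are the projections, so
$$
\pi_i(\mathbf{K}^q/\mathbf{K}^{q+1})={\prod}'_{Z\in Y^{(q)}}K_i(\kappa(Z)).
$$
In particular all $\mathbf{K}^q$ are connective, and we have an exact sequence
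$$
\pi_0\mathbf{K}^{q+1}\to\pi_0\mathbf{K}^q\overset{c}{\to}z^q(Y)\to0.
$$
It yields a surjection $z^q(Y)\to\Phi^q/\Phi^{q+1}$.

Consider the boundary map $\pi_1(\mathbf{K}^{q-1}/\mathbf{K}^q)\to\pi_0\mathbf{K}^q$. Its image dies in $K_0(Y)$. Its composite with $c$ is $\pm{\rm div}$, because this holds for each $R_j$. So the surjection descends to
$$
\gamma_q:\CH^q(Y)\twoheadrightarrow\Phi^q/\Phi^{q+1}.
$$

Now let $q\geq1$. Apply \eqref{eqn:newton} on $\Spec(R_j)$ with supports in closed sets of codimension at least $a$. Take the colimit over these sets, and then the homotopy limit over $j$. Cohomology with these supports is computed by the part of the Gersten complex in degrees at least $a$.

For $a>q$, this part is zero. Hence $s_q(\Phi^{q+1})=0$.

For $a=q$, it is the group of cycles. So the composite $\pi_0\mathbf{K}^q\to K_0(Y)\to\CH^q(Y)$ lifts to a map $\tilde{s}_q:\pi_0\mathbf{K}^q\to z^q(Y)$. We claim that $\tilde{s}_q=q!\,c$. The coefficient of $Z$ can be computed over the regular local ring $R_{I(Z)}$. Its $K_0$ with supports in the closed point is generated by the residue field. A regular system of parameters defines a flat morphism to $\mathbb{A}^q_F$, under which the origin pulls back to the reduced closed point. The claim thus follows from the case of the origin recalled above.

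We conclude that $s_q\circ\gamma_q=q!$, which is also clear for $q=0$. After inverting $d!$, the surjection $\gamma_q$ is therefore bijective, with inverse $s_q/q!$. So $\ch$ maps $\Phi^q$ into the sum of the Chow groups of codimension at least $q$, and it is an isomorphism on the graded pieces of these finite filtrations.
\end{proof}

\section{The comparison homomorphisms}

We now relate the vector bundles of \S\ref{sec:cycles} to formal classes, first on a general $Y$ and then on $J^{\an}$.

\subsection{Comparison with continuous $K$-theory}

\begin{prop}\label{prop:cont}
The map $\pi_0\holim_jK(A_j)\to K_0^{\cont}(Y)$ is an isomorphism.
\end{prop}

\begin{proof}
By \eqref{eqn:DKC}, the fiber of $\holim K(A_j)\to K^{\cont}(Y)$ is
$$
\holim_j\holim_mK(A_j^{\circ},(\pi^m))\simeq\holim_{m\geq1}K(A_m^{\circ},(\pi^m)).
$$
By Lemma \ref{lem:low} and the Milnor sequence, its $\pi_{-1}$ is zero and its $\pi_0$ is $\varprojlim^1(1+\pi^mA_m^{\circ})$.

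The last group also vanishes. Given $u_m\in1+\pi^mA_m^{\circ}$, the product $v_m=\prod_{i\geq m}u_i$ converges in $1+\pi^mA_m^{\circ}$, and $u_m=v_m/v_{m+1}$.
\end{proof}

\subsection{Degenerating torsors}\label{sec:models}

Let $X\subset\mathbb{P}^N_V$ and $J$ be as in \S\ref{sec:central}. We regard points of $\mathbb{P}^N$ as lines. Let $\mathbb{M}$ be the affine space of $(N+1)\times(N+1)$ matrices $e=(e_{ab})$ over $V$.

\begin{defn}
For $r\geq0$, let $J_r\subset X\times\mathbb{M}$ be the closed subscheme of pairs $(x,e)$ such that all columns of $e$ lie on the line $x$ and
$$
{\rm tr}(e)=\pi^r.
$$
Let $p_r:J_r\to X$ be the projection. Define $J_r\to J_{r+1}$ by $(x,e)\mapsto(x,\pi e)$.\qed
\end{defn}

Without the trace condition, these pairs form the vector bundle $\cO_X(-1)^{N+1}$. The trace is a surjection from this bundle to $\cO_X$, and $J_r$ is a torsor under its kernel. In particular $J_r$ is regular and flat over $V$.

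The transition maps are isomorphisms over $F$. They identify all generic fibers with $J=J_{0,F}$. Where the trace is invertible, the matrix $e$ determines $x$. So the projective morphism $J_r\to\mathbb{M}$ is a closed immersion over $F$, and for $r=0$ it is a closed immersion over $V$.

Put $B_r:=\Gamma(J_r,\cO)$. This ring is finite over $\cO(\mathbb{M})$ and flat over $V$, and $B_r[1/\pi]=\cO(J)$. The morphism $J_r\to\Spec(B_r)$ is proper, and it is an isomorphism over $F$. The matrix coordinates on $J_r$ restrict to the functions $\pi^re_{ab}$ on $J$. Hence $A_r:=\widehat{B}_r[1/\pi]$ is the algebra of the affinoid
$$
\{e\in J^{\an}\mid |e_{ab}|\leq|\pi|^{-r}\text{ for all }a,b\}.
$$
These affinoids exhibit $J^{\an}$ as a smooth connected quasi-Stein space.

By Lemma \ref{lem:invariance}, we have maps, compatible in $r$,
\begin{equation}\label{eqn:zigzag}
C(X)\overset{p_r^*}{\longrightarrow}C(J_r)\overset{\sim}{\longleftarrow}C(B_r)\overset{\sim}{\longrightarrow}C(\widehat{B}_r)\overset{\sim}{\longrightarrow}C(A_r^{\circ}).
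\end{equation}

\begin{prop}\label{prop:torsor}
The maps \eqref{eqn:zigzag} induce an equivalence $C(X)\simeq K^{\cont}(J^{\an})$.
\end{prop}

\begin{proof}
We must show that $C(X)\to\holim_rC(J_r)$ is an equivalence. We treat separately the two terms in the definition of $C$. Write $J_{r,m}$ for $J_r$ modulo $\pi^m$.

The schemes $X$ and $X_F$ are regular. By Quillen's homotopy property \cite[\S7, Proposition 4.1]{Quillen}, we have $K(X)\simeq K(J_r)$ and $K(X_F)\simeq K(J)$. Hence $K(X\on X_1)\simeq K(J_r\on J_{r,1})$ for each $r$.

Now fix $m$. For $r\geq m$, the trace condition on $J_{r,m}$ reads ${\rm tr}(e)=0$. So $p_r$ has the section $\sigma_r(x)=(x,0)$ over $X_m$. These sections commute with the transition maps, and they split the tower as
$$
K(J_{r,m})\simeq K(X_m)\oplus T_r,\qquad T_r:={\rm fib}(\sigma_r^*).
$$
The transition map $J_{r,m}\to J_{r+m,m}$ multiplies $e$ by $\pi^m=0$, so it equals $\sigma_{r+m}\circ p_r$. Thus $T_{r+m}\to T_r$ is zero on homotopy groups, and $\holim_rT_r=0$.

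We have shown that $K(X_m)\simeq\holim_rK(J_{r,m})$. Taking the homotopy limit over $m$ and exchanging the two limits, we get $K^{\cont}(X)\simeq\holim_rK^{\cont}(J_r)$.
\end{proof}

\subsection{Specialization}\label{sec:sp}

Let $U=\Spec(B)$ be a smooth connected affine $V$-scheme, and put $A=\widehat{B}[1/\pi]$. Then $\Sp(A)$ is an affinoid subdomain of $U_F^{\an}$, and $\widehat{B}$ is regular. We define
$$
\spe:\CH^q(U_F^{\an})\to\CH^q(\Spec(A))\to\CH^q(U_1).
$$
The first map is restriction. The second takes the closure of a cycle in $\Spec(\widehat{B})$ and intersects it with the divisor $\{\pi=0\}$, as in \cite[\S20.3]{Fulton}.

There is a corresponding map for bundles. Let $Z$ be a regular noetherian flat $V$-scheme with regular special fiber. Then $K_{-1}(Z\on Z_1)=0$ and $K_0(Z\on Z_1)=K_0(Z_1)$. Push-forward to $Z$ followed by restriction to $Z_1$ is zero, because it sends a bundle $E$ to $[{\rm Tor}_0]-[{\rm Tor}_1]=[E]-[E]$. So restriction induces a map
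$$
\rho_Z:\pi_0C(Z)\to K_0(Z_1),
$$
which is natural in $Z$. We define
$$
\spe:K_0(U_F^{\an})\to K_0(A)\to\pi_0C(\widehat{B})\overset{\rho}{\to}K_0(U_1).
$$

\begin{lem}\label{lem:sp}
We have $\spe\circ\ch=\ch\circ\spe$ on $K_0(U_F^{\an})_{\Q}$. On $K_0$, the map $\spe$ commutes with pull-back along morphisms of smooth connected affine $V$-schemes.
\end{lem}

\begin{proof}
Let $y\in K_0(U_F^{\an})$. Since $\widehat{B}$ is regular, the image of $y$ in $K_0(A)$ extends to a class $\tilde{y}\in K_0(\widehat{B})$, and $\spe(y)=\tilde{y}|_{U_1}$. The class $\ch(\tilde{y})$ extends $\ch(y)|_{\Spec(A)}$. Intersection with a Cartier divisor commutes with Chern classes, which gives the first assertion. The second follows from the naturality of $\rho$.
\end{proof}

When $X$ is smooth over $V$, we apply this to $U=J_0$. Its special fiber is a vector bundle torsor over $X_1$, so it has the same $K_0$ and the same Chow groups as $X_1$. This defines the maps $\spe$ of Theorem \ref{thm:main}.

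\begin{remk}\label{remk:etale}
The definition of the class of an analytic cycle in \S\ref{sec:intro hodge} matches what happens in \'etale cohomology. Let $\ell$ be a prime invertible in $k$. By the comparison theorems of Berkovich and Huber, the geometric $\ell$-adic cohomology of $J^{\an}$ is that of $X_F$, and restriction to $\Sp(A_0)$ is the specialization isomorphism with the cohomology of $X_1$. So the $\ell$-adic Chern classes of an analytic bundle on $J^{\an}$ are those of its specialization. We do not use this fact.\qed
\end{remk}

\section{The proofs of the main theorems}

\subsection{The cycle model}

\begin{proof}[Proof of Theorem \ref{thm:stein}]
The first isomorphism follows from Propositions \ref{prop:bundles} and \ref{prop:cont}. The second is Proposition \ref{prop:chern}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Since $X$ is regular, we have $K_0(X\on X_1)=G_0(X_1)$ and $K_{-1}(X\on X_1)=0$. So the sequence
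$$
G_0(X_1)\to K_0^{\cont}(X)\to\pi_0C(X)\to0
$$
is exact. By Proposition \ref{prop:torsor} and Theorem \ref{thm:stein}, we have
$$
\pi_0C(X)\simeq K_0^{\cont}(J^{\an})\simeq K_0(J^{\an}).
$$
This defines $\alpha$ and gives the exact sequence. The map $K(Z_F)\to C(Z)$ is natural in $Z$. Applying this to the schemes in \eqref{eqn:zigzag} gives the description of $\alpha$ on $K_0(X)$.

(2) This is Theorem \ref{thm:stein} for $Y=J^{\an}$.

(3) We have $J_0=\Spec(B_0)$. By the construction of $\alpha$, the image of $\alpha(x)$ in $\pi_0C(\widehat{B}_0)$ is the pull-back of $x$. By the naturality of $\rho$, we get
\begin{equation}\label{eqn:sp alpha}
\spe(\alpha(x))=x|_{X_1}\quad\text{in }K_0(X_1).
\end{equation}
Now apply Lemma \ref{lem:sp}.
\end{proof}

\subsection{The Hodge condition}

We use the following known criterion for formal lifting. In case (\textbf{P}) it is \cite[Theorem D]{AMMN}, which extends the theorem of \cite{BEK1}. In case (\textbf{E}) it is \cite[Theorem 1.1]{Mor1}; see also \cite[Remark 1.3]{BEK2}.

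\begin{thm}\label{thm:formal}
Let $X$ be smooth and projective over $V$, in case {\rm(\textbf{P})} or {\rm(\textbf{E})}. A class $x\in K_0(X_1)_{\Q}$ lifts to $K_0^{\cont}(X)_{\Q}$ if and only if $\cl(\ch_q(x))\in\Fil^qH^{2q}_{\dR}(X_F/F)$ for all $q$.
\end{thm}

Some of these sources use $\varprojlim K_0(X_m)$ in place of $K_0^{\cont}(X)$. The two groups have the same image in $K_0(X_1)$, by the Milnor sequence.

\begin{proof}[Proof of Theorem \ref{thm:hodge}]
Since $X_1$ is smooth, there is a unique $x\in K_0(X_1)_{\Q}$ with $\ch(x)=\xi$. By Theorem \ref{thm:formal}, condition (1) holds if and only if $x$ lifts to $K_0^{\cont}(X)_{\Q}$.

If $\hat{x}$ is such a lift, then $z=\ch_q(\alpha(\hat{x}))$ specializes to $\xi$, by Theorem \ref{thm:main}(3). Conversely, suppose $\xi=\spe(z)$. By Theorem \ref{thm:main}(1) and (2), we have $z=\ch(\alpha(\hat{x}))$ for some $\hat{x}\in K_0^{\cont}(X)_{\Q}$. Then $\ch(\hat{x}|_{X_1})=\xi$, so $\hat{x}$ lifts $x$. This proves the equivalence.

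For the last assertion, the torsor $J_0\to X$ has a section $\sigma$ over the affine scheme $U$. By Lemma \ref{lem:sp} and \eqref{eqn:sp alpha}, the class $\sigma^*\alpha(\hat{x})\in K_0(U_F^{\an})_{\Q}$ specializes to $x|_{U_1}$. So its Chern character in codimension $q$ specializes to $\xi|_{U_1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hodge}]
(1) The conjecture says that $\cl(\xi)$ is algebraic on $X_F$ whenever it lies in $\Fil^q$. By Theorem \ref{thm:hodge}, these classes are exactly the analytic ones.

(2) By Katz--Messing \cite{KM}, the crystalline K\"unneth components of the diagonal of $X_1$ are classes of algebraic cycles with rational coefficients. Under the comparison isomorphism they become the de Rham K\"unneth components of $X_F$. These lie in $\Fil^n$ for $n=\dim X_F$. Apply Theorem \ref{thm:hodge} to $X\times_VX$.

(3) We use the family constructed by Deligne \cite[proof of Theorem 4.8]{Deligne}. Its base is a smooth connected Shimura variety $S$, and the family is defined over $\overline{\Q}$. The Weil classes form a constant local system of Hodge classes. They are algebraic at a point $s\in S(\overline{\Q})$ whose fiber is isogenous to a power of an elliptic curve. Choose a morphism $\Spec(\overline{\Q}[[t]])\to S$ that sends the closed point to $s$ and the generic point to the generic point. Then apply Theorem \ref{thm:hodge} in case (\textbf{E}).
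\end{proof}

\begin{remk}
Theorem \ref{thm:main} makes no assumption on the characteristic or on $k$. So every other criterion for formal lifting gives analytic cycles in the same way. This applies to \cite[Theorem 1.2]{BEK2}, which covers abelian schemes over $k[[t]]$ for any field $k$ of characteristic $0$. It also applies to the results of Morrow \cite{Mor2} on the variational Tate conjecture in equal characteristic $p$.\qed
\end{remk}

\subsection{The relative parts}

\begin{proof}[Proof of Theorem \ref{thm:relative}]
Put $L:=\holim_mK(X_m,X_1)$. We have an exact sequence
\begin{equation}\label{eqn:relative}
K_1(X_1)\to\pi_0L\to K_0^{\cont}(X)\to K_0(X_1)\to\pi_{-1}L.
\end{equation}

(1) Beilinson \cite[(0.2.1)]{Bei} proves that
$$
(\pi_{n-1}L)_{\Q}\simeq\bigoplus_qH^{2q-n}_{\dR}(X_F)/\Fil^q.
$$
By \S\ref{sec:sp}, the image of $G_0(X_1)$ in $K_0^{\cont}(X)$ dies in $K_0(X_1)$. Divide the middle term of \eqref{eqn:relative} by this image, tensor with $\Q$, and apply Theorem \ref{thm:main}. This gives the exact sequence. The kernel of its first map is an extension of a subquotient of $G_0(X_1)_{\Q}$ by a quotient of $K_1(X_1)_{\Q}$. Both groups are countable, because $k$ is finite.

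(2) Here $X_1=W$, and every class on $W$ extends to $X$. Since $[\cO_W]=0$ in $K_0(X)$, the projection formula shows that $G_0(W)\to K_0(X)$ is zero. So $\alpha$ is an isomorphism. The projections $X_m\to W$ split \eqref{eqn:relative}, and we get
$$
K_0(J^{\an})\simeq K_0(W)\oplus\pi_0L.
$$

For every ring $B$ there is a natural equivalence $\holim_mK(B[t]/(t^m),(t))\simeq\Sigma\,{\rm TR}(B)$, by Hesselholt \cite{Hesselholt} and McCandless \cite{McC}. For a $\Q$-algebra $B$, the Tate terms in ${\rm TR}(B)$ vanish, so the ghost map identifies it with $\prod_{i\geq1}{\rm HH}(B/\Q)$. By Zariski descent and the Hochschild--Kostant--Rosenberg theorem, we obtain
$$
\pi_0L\simeq\prod_{i\geq1}{\rm HH}_{-1}(W/\Q)\simeq\bigoplus_q\prod_{i\geq1}H^q(W,\Omega^{q-1}_{W/\Q}).
$$
In characteristic $0$, we have $\mathbb{W}\Omega_W^{q-1}\simeq\prod_{i\geq1}\Omega^{q-1}_{W/\Q}$. Computing with a finite affine covering, we see that cohomology commutes with this product. So $\pi_0L\simeq\bigoplus_qH^q(W,\mathbb{W}\Omega_W^{q-1})$, which is a $\Q$-vector space. We conclude by Theorem \ref{thm:main}(2).
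\end{proof}

\end{document}
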